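\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}

\title{Exact sampling of planar bipartite dimer models\\ in polylogarithmic parallel time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the dimer model on an arbitrary weighted planar bipartite graph. Conditioning on the absence of one edge changes the correlation kernel by a product of two functions, and these two functions turn the model into a random spanning forest. We deduce that a random perfect matching can be sampled exactly in expected time $O(\log^2 n)$ on polynomially many processors. This settles, for bipartite graphs, the question of Anari, Hu, Saberi, and Schild whether planar perfect matchings can be sampled in RNC. The best previous bound was $\widetilde O(n^{1/4})$. By iterating a reduction of the domain, we also sample planar ferromagnetic Ising models at any temperature in expected time $O(\log^3 n)$.
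\end{abstract}

\section{Introduction}

Let $G$ be a finite planar bipartite graph with white vertices $W$, black vertices $B$, and edges $E$, which has at least one perfect matching. Given weights $\nu:E\to(0,\infty)$, the dimer model is the probability measure
\begin{equation}\label{def:P}
\PP(M)=\frac1Z\prod_{e\in M}\nu(e)
\end{equation}
on the perfect matchings $M$ of $G$. Random domino and lozenge tilings of finite regions, with or without holes, are examples.

Edges which lie in no perfect matching can be deleted, and $\PP$ factorises over connected components. We call $G$ \emph{elementary} if it is simple and connected, has at least four vertices, and each of its edges lies in a perfect matching. An elementary graph is $2$-connected, and $G-w-b$ has a perfect matching for all $w\in W$ and $b\in B$ \cite[Section 4.1]{LP}.

Draw an elementary graph on the sphere. By \cite{Kasteleyn} there are signs $\kappa(e)=\pm1$ such that
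\begin{equation}\label{eq:kasteleyn}
\prod_{e\in\partial f}\kappa(e)=(-1)^{k+1}\qquad\text{for every face $f$ of length $2k$.}
\end{equation}
Let $A$ be the $W\times B$ matrix with $A(w,b)=\kappa(e)\nu(e)$ if $e=wb$ is an edge, and with zeros elsewhere. Then $Z=|\det A|$, and $M$ is a determinantal point process on $E$ \cite{Kenyon}: for distinct edges,
\begin{equation}\label{def:K}
\PP(e_1,\dots,e_m\in M)=\det\big[K(e_i,e_j)\big]_{i,j=1}^m,\qquad K(wb,w'b')=A(w,b)A^{-1}(b,w').
\end{equation}

\medskip

Determinants can be evaluated in polylogarithmic time on polynomially many processors, so the same holds for $Z$ and for each probability \eqref{def:K}. The usual way to pass from counting to sampling, however, reveals the edges one after another. Anari, Hu, Saberi, and Schild \cite{AHSS} asked whether the structures counted by determinants can also be sampled in polylogarithmic parallel time, that is, in RNC. They named arborescences, determinantal point processes, directed Eulerian tours, and planar perfect matchings, and they solved the first case. Determinantal processes with a positive semidefiniteness condition and Eulerian tours were treated in \cite{AHLVXY,ACV}. That method needs bounded covariance matrices, and this fails for matchings already on a long even cycle.

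For planar perfect matchings, the parallel time was lowered to $\widetilde O(n^{1/2})$ in \cite{ABTV} and to $\widetilde O(n^{1/3})$ in \cite{AGR}. The algorithm of \cite{Auto}, applied to planar separators, gives $\widetilde O(n^{1/4})$. We know of no better bound for general planar bipartite graphs. Local Markov chains do not help: on a hexagon of side $N$, the flip dynamics with all sites updated at unit rate has mixing time $N^{2+o(1)}$ \cite{AT}.

Our main result removes the polynomial factor. The weights are positive rationals written in binary, and $n\geq2$ is an upper bound for the length of the input. In particular, $n$ bounds the numbers of vertices and edges.

\begin{theorem}\label{thm:main}
There is a randomised parallel algorithm which, given a weighted planar bipartite graph with a perfect matching, returns a perfect matching whose law is exactly \eqref{def:P}. It uses $n^{O(1)}$ processors and expected time $O(\log^2n)$.
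\end{theorem}

\begin{remark}
The proof shows that the algorithm stops within time $O(\log^3n)$ with probability $1-O(1/n)$. Increasing $n$ and cutting the algorithm off therefore gives a sampler with total variation error $\varepsilon$ and worst-case time $O(\log^3(n/\varepsilon))$.
\end{remark}

\begin{remark}
Bipartiteness is essential in our proof, and the question of \cite{AHSS} remains open for general planar graphs. In Section \ref{sec:ising} we treat one model whose usual dimer representation is not bipartite, the planar ferromagnetic Ising model.
\end{remark}

We now describe the structure behind Theorem \ref{thm:main}. Let $G$ be elementary, and fix an edge $e_0=w_0b_0$. The probability $p_0=\PP(e_0\in M)$ lies in $(0,1)$, since $b_0$ has at least two edges. We reduce the domain of the point process by conditioning on $e_0\notin M$. On $E\setminus\{e_0\}$, the conditioned process has the kernel $K_{e_0}=K(1-1_{\{e_0\}}K)^{-1}$, which equals
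\begin{equation}\label{eq:conditioned}
K_{e_0}(wb,w'b')=K(wb,w'b')+A(w,b)\,\sigma(b)\,\rho(w'),
\end{equation}
where
\begin{equation}\label{def:rhosigma}
\sigma(b)=A^{-1}(b,w_0),\qquad \rho(w)=\frac{A(w_0,b_0)A^{-1}(b_0,w)}{1-p_0}.
\end{equation}
We record the effect of the reduction on the one-point function,
\begin{equation}\label{def:phi}
\varphi(e)=\PP(e\in M\mid e_0\notin M)-\PP(e\in M),\qquad e\in E,
\end{equation}
and we call the weights \emph{regular} if $\varphi$ has no zeros. We will see that a slight thinning makes any weights regular.

A \emph{corner} is an angle between two consecutive edges at a vertex. It is \emph{alternating} if $\varphi$ has opposite signs on these two edges, and \emph{flat} otherwise. The two faces adjacent to $e_0$ are the \emph{root faces}.

\begin{theorem}\label{thm:signs}
Let $G$ be elementary with regular weights. Then every vertex has exactly two alternating corners. The root faces contain no flat corner. Every other face contains exactly one flat corner at a black vertex and exactly one at a white vertex.
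\end{theorem}

This sign pattern defines a directed graph on the faces, as follows. Let $b$ be a black vertex of degree $d$. Its two alternating corners divide its edges into a positive run and a negative run. We choose one of these two corners and list both runs starting from it. Since $b$ is always matched, $\varphi$ sums to zero at $b$, so $|\varphi|$ has the same sum $L_b$ over the two runs.

Each run cuts $[0,L_b]$ into consecutive intervals of lengths $|\varphi(e)|$. The $d-2$ cut points correspond to the flat corners at $b$, and the points $0$ and $L_b$ correspond to the alternating corners. We arrange these $d$ points in increasing order, with the positive run first in case of a tie. Let $f_{b,1},\dots,f_{b,d}$ be the faces containing the corresponding corners. They are distinct because $G$ is $2$-connected.

For $1\le i<d$, the \emph{piece} $a=(b,i)$ is the interval between the $i$-th and the $(i+1)$-th point, and $\ell(a)\geq0$ is its length. We write $e^+(a)$ and $e^-(a)$ for the edges of the two runs which lie over it. Precisely, if $j$ cut points of a run occur among the first $i$ points, we take the $(j+1)$-th edge of that run. By construction,
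\begin{equation}\label{eq:lengths}
|\varphi(e)|=\sum_{a:\ e\in\{e^+(a),\,e^-(a)\}}\ell(a).
\end{equation}

By Theorem \ref{thm:signs}, every non-root face equals $f_{b,i}$ for a unique pair $(b,i)$ with $1<i<\deg b$. We give it two outgoing arcs: one to $f_{b,i-1}$, which \emph{uses} the piece $(b,i-1)$, and one to $f_{b,i+1}$, which uses $(b,i)$. A \emph{forest} is a choice of one outgoing arc at every non-root face which creates no directed cycle.

A forest cannot use a piece twice, since this would create a cycle of length two. It therefore leaves exactly one piece $a_b$ unused at each black vertex $b$. We give the forest the weight $\prod_b\ell(a_b)$. A perfect matching is \emph{compatible} with the forest if it contains $e^+(a_b)$ or $e^-(a_b)$ for every $b$.

\begin{theorem}\label{thm:forest}
Let $G$ be elementary with regular weights. Every forest $T$ is compatible with exactly two perfect matchings, $M^+(T)\not\ni e_0$ and $M^-(T)\ni e_0$. The total weight of the forests is positive. If $T$ is chosen with probability proportional to its weight, then $M^+(T)$ has law $\PP(\,\cdot\mid e_0\notin M)$ and $M^-(T)$ has law $\PP(\,\cdot\mid e_0\in M)$.
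\end{theorem}

Formula \eqref{eq:conditioned} has an analogue in the work of Claeys and Gideonse \cite{CG} on multi-time determinantal processes. They show that removing a cluster of sites preserves the form of the kernel and adds a bounded number of generating functions. These functions describe the whole conditioned process, and not only a void probability. Our conditioning corresponds to the smallest possible cluster, for which the new functions are $\rho$ and $\sigma$. We also use the soft reductions of \cite{CG,CGl} to avoid degenerate weights. On a general graph there are no contour integrals, and the linear system \eqref{def:rhosigma} takes the place of their Riemann-Hilbert problem.

\medskip

Two further ingredients come from earlier work. The first is the correspondence between matchings and forests. For a special class of graphs it is Temperley's bijection, see \cite{KPW}. Kenyon and Sheffield \cite{KS} extended it to nondegenerate planar bipartite graphs, by building from null vectors of the Kasteleyn matrix a tiling by convex polygons, called a T-graph. Theorem \ref{thm:forest} is a version of their theorem, and the subdivision into pieces is theirs. Our version needs only the real function \eqref{def:phi} and allows pieces of length zero. It replaces the geometric embedding by a count of sign changes, of the kind used in Cauchy's rigidity theorem and in \cite{GGT}.

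The second ingredient is the parallel sampler for arborescences of \cite{AHSS}. We prove the variant that we need, whose output is exact. To our knowledge, the consequence of \cite{KS} for parallel sampling has not been drawn before.

\paragraph{Outline.} In Section \ref{sec:kernel} we study the conditioned kernel and prove Theorem \ref{thm:signs}. Theorem \ref{thm:forest} is proved in Section \ref{sec:forest}, and Theorem \ref{thm:main} in Section \ref{sec:sampling}. Section \ref{sec:ising} contains the application to the Ising model.

\section{The kernel conditioned on a missing edge}\label{sec:kernel}

In this section and the next, $G$ is elementary.

\subsection{Hard reduction}

The operator $1_{\{e_0\}}K$ has rank one and trace $p_0$. Hence
\[
K_{e_0}(e,e')=K(e,e')+\frac{K(e,e_0)K(e_0,e')}{1-p_0},
\]
which is \eqref{eq:conditioned}.

\begin{lemma}\label{lem:phi}
The function $\varphi$ sums to zero over the edges at any vertex. Moreover $\varphi(e_0)=-p_0<0$, and
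\begin{equation}\label{eq:gauge}
\varphi(e)=\rho(w)\,\kappa(e)\nu(e)\,\sigma(b)\qquad\text{for every }e=wb\neq e_0.
\end{equation}
\end{lemma}

\begin{proof}
Both probabilities in \eqref{def:phi} sum to one at each vertex, and the value of $\varphi(e_0)$ is clear. For $e\ne e_0$, formula \eqref{def:K} gives
\[
\PP(e\in M,\ e_0\notin M)=(1-p_0)K(e,e)+K(e,e_0)K(e_0,e).
\]
Thus $\varphi(e)=K_{e_0}(e,e)-K(e,e)$, and \eqref{eq:gauge} follows from \eqref{eq:conditioned}.
\end{proof}

\subsection{Soft reduction}

Given $\lambda\in[0,1)^E$, retain each edge $e$ of $M$ independently with probability $\lambda_e$, and condition on the event that no edge is retained. The resulting law $\PP_\lambda$ of $M$ is again a dimer model on $G$, with weights $\nu_\lambda(e)=(1-\lambda_e)\nu(e)$.

\begin{lemma}\label{lem:soft}
There is a nonzero polynomial $\Pi$ in $(\lambda_e)_{e\in E}$, of degree at most $\frac12(|W|+|B|)^2$, such that $\nu_\lambda$ is regular whenever $\Pi(\lambda)\neq0$.
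\end{lemma}

\begin{proof}
By Lemma \ref{lem:phi}, it suffices that the functions $\rho$ and $\sigma$ associated with $\nu_\lambda$ have no zeros. By Cramer's rule, each of their $|W|+|B|$ values is a nonzero multiple of a minor of the Kasteleyn matrix of $\nu_\lambda$, obtained by deleting one row $w$ and one column $b$.

This minor is a signed sum over the perfect matchings of $G-w-b$. There is at least one such matching, and different matchings give different monomials in the variables $1-\lambda_e$. The minor is therefore a nonzero polynomial of degree less than $|W|=|B|$. We let $\Pi$ be the product of these minors.
\end{proof}

\subsection{Counting sign changes}

\begin{proof}[Proof of Theorem \ref{thm:signs}]
At each vertex, $\varphi$ sums to zero and has no zeros, so it takes both signs. Each vertex thus has at least two alternating corners.

Let $f$ be a non-root face of length $2k$. Its boundary is a simple cycle which avoids $e_0$. In the product of \eqref{eq:gauge} along this cycle, every factor $\rho(w)$ and $\sigma(b)$ appears twice. By \eqref{eq:kasteleyn}, the product of $\varphi$ along $\partial f$ has sign $(-1)^{k+1}$.

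The $k$ black corners of $f$ divide its edges into $k$ pairs. The number of alternating black corners is therefore congruent to $k+1$ modulo $2$, and the number of flat black corners is odd. The same holds for white corners. Hence $f$ has at least one flat corner of each colour.

Let $F$ be the number of faces. The two root faces are distinct because $G$ is $2$-connected. There are $2|E|$ corners in all, so
\[
2|E|\ \geq\ 2\big(|W|+|B|\big)+2(F-2).
\]
By Euler's formula the two sides are equal. All the above lower bounds are thus attained, and no flat corner is left for the root faces.
\end{proof}

\section{Spanning forests}\label{sec:forest}

We assume in this section that the weights are regular.

\subsection{A pair of dual graphs}

Let $\Gamma$ be the multigraph whose vertices are the faces of $G$ and whose edges are the pieces, with $(b,i)$ joining $f_{b,i}$ to $f_{b,i+1}$. Let $\Gamma^*$ be the multigraph on $W$ which has, for each piece $a$, an edge $a^*$ joining the white ends of $e^+(a)$ and $e^-(a)$.

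\begin{lemma}\label{lem:dual}
The graphs $\Gamma$ and $\Gamma^*$ are connected. They can be drawn on the sphere as dual graphs, with $a^*$ dual to $a$.
\end{lemma}

\begin{proof}
Let $b$ have degree $d$. Surround the edges at $b$ by a thin closed disc whose boundary passes through the $d$ neighbours of $b$. We choose these discs so that they meet each other only at white vertices. The neighbours divide the boundary into $d$ arcs, one in each face $f_{b,i}$. The edges at $b$ cut the disc into $d$ regions, one for each arc.

Erase $b$ and its edges, and draw the chords $(b,1)^*,\dots,(b,d-1)^*$ in the disc. The first chord joins the first vertices of the two runs, and the last chord joins their last vertices. From one chord to the next, one endpoint stays fixed and the other advances by one place along its run. Hence the chords do not cross, and they connect all neighbours of $b$. They also cut the disc into $d$ regions, the $i$-th of which borders exactly the arc in $f_{b,i}$.

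After doing this for every $b$, we have a connected drawing of $\Gamma^*$. Its faces correspond to those of $G$, and $(b,i)^*$ separates $f_{b,i}$ from $f_{b,i+1}$. Its dual is thus $\Gamma$.
\end{proof}

\subsection{Selections}

A \emph{selection} is a choice of one piece $a_b$ at each black vertex $b$. Its weight and its compatible matchings are defined as for forests.

Given a selection, there is exactly one choice of outgoing arcs which uses all the unselected pieces. Namely, if $a_b=(b,i)$, then $f_{b,j}$ points to $f_{b,j-1}$ for $1<j\le i$, and to $f_{b,j+1}$ for $i<j<\deg b$. Forests are thus the same as selections whose arcs contain no directed cycle.

The two corners at $b_0$ next to $e_0$ lie in the root faces, so they are alternating. It follows that $e_0$ is the only negative edge at $b_0$. It also follows that the pieces at $b_0$ form a path in $\Gamma$ from one root face to the other.

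\begin{lemma}\label{lem:cycle}
A selection which is not a forest has no compatible perfect matching.
\end{lemma}

\begin{proof}
Let $\gamma$ be a directed cycle of its arcs. No piece is used twice, so $\gamma$ is a simple closed curve in $\Gamma$. From any vertex on the path of $b_0$, the arcs lead to a root face. This path is therefore disjoint from $\gamma$, and both root faces lie on the same side of $\gamma$. Let $U$ be the open disc on the other side.

Let $v$, $m$, and $r$ be the numbers of vertices, edges, and faces of $\Gamma$ in $U$. Euler's formula gives $v-m+r=1$. An unselected edge in $U$ is used by the arc of exactly one of its endpoints. This endpoint lies in $U$, because the arcs of the vertices of $\gamma$ follow $\gamma$. Conversely, each vertex in $U$ is a non-root face, and its arc uses an edge in $U$.

Hence exactly $m-v=r-1$ selected pieces lie in $U$, and none lies on $\gamma$. By Lemma \ref{lem:dual}, the $r$ faces of $\Gamma$ in $U$ correspond to $r$ white vertices. A compatible matching can cover these only through the $r-1$ selected pieces in $U$, so it cannot be perfect.
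\end{proof}

\begin{lemma}\label{lem:two}
For a forest, the edges $a_b^*$ with $b\ne b_0$ form a spanning tree of $\Gamma^*$. For each sign $\pm$, exactly one compatible perfect matching $M^\pm$ contains $e^\pm(a_{b_0})$. It is obtained by rooting this tree at the white end of $e^\pm(a_{b_0})$, and matching each $b\neq b_0$ with the endpoint of $a_b^*$ farther from the root.
\end{lemma}

\begin{proof}
The used pieces form a spanning forest of $\Gamma$ with two components, one for each root face. All pieces on the path of $b_0$ except $a_{b_0}$ are used, so $a_{b_0}$ joins the two components. Adding it gives a spanning tree of $\Gamma$. By planar duality, the remaining pieces give a spanning tree of $\Gamma^*$.

Once $b_0$ is matched, a compatible perfect matching amounts to a bijection which assigns to each tree edge one of its endpoints, never the root. Removing leaves one at a time shows that the stated bijection is the only one.
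\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forest}]
Since $e^-(a_{b_0})=e_0$, the first assertion follows from Lemma \ref{lem:two}. Let $M$ be a perfect matching. Multiplying \eqref{eq:lengths} over $e\in M$, we see that $\prod_{e\in M}|\varphi(e)|$ is the total weight of the selections compatible with $M$. By Lemma \ref{lem:cycle}, all of these are forests. In particular, the forests have positive total weight.

It follows that $M^+(T)$ takes each value $M\not\ni e_0$ with probability proportional to $\prod_{e\in M}|\varphi(e)|$. The same holds for $M^-(T)$ and each $M\ni e_0$. By \eqref{eq:gauge},
\[
\prod_{e\in M}|\varphi(e)|=c\prod_{e\in M}\nu(e),
\]
where $c>0$ depends only on whether $e_0\in M$. This proves the theorem.
\end{proof}

\section{Parallel sampling of perfect matchings}\label{sec:sampling}

\paragraph{Model of computation.} We use a parallel random access machine with $n^{O(1)}$ processors, words of $O(\log n)$ bits, and fair random bits. A \emph{round} is a computation which takes time $O(\log^2n)$. On data of size $n^{O(1)}$, each of the following tasks takes one round \cite{Berkowitz,KR,Vazirani}:
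\begin{itemize}
\item sums and products of rational numbers, stored as unreduced fractions, and determinants, inverses, and powers of rational matrices;
\item sorting, connected components, planar embedding, Kasteleyn signs, and counting the perfect matchings of a planar graph;
\item all partial compositions of a sequence of maps of a finite set.
\end{itemize}
To draw from an explicit rational distribution, we make $n$ simultaneous rejection trials, each of which succeeds with probability at least $1/2$. Polynomially many exact draws thus take $O(1)$ rounds, both in expectation and outside an event of exponentially small probability.

\paragraph{First entrances of a Markov chain.} A chain whose transition probabilities have polynomially many bits may need exponentially long to visit all its states. The hierarchy of blocks and the reuse of precomputed lists, which overcome this in the next proof, follow \cite{AHSS}. We obtain an exact output by restarting the chain at a stopping time.

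\begin{lemma}\label{lem:chain}
Let $X$ be an irreducible Markov chain on a set $V$ with $2\leq|V|\le n$, started at a state $r$. Suppose that its transition matrix has zero diagonal and rational entries with $n^{O(1)}$ bits. Then the family of steps by which $X$ first enters the states $v\ne r$ can be sampled exactly in $O(1)$ rounds, both in expectation and with probability $1-O(n^{-5})$.
\end{lemma}

\begin{proof}
\emph{Blocks.} Let $q(u,v)$ be the stationary probability of the step $(u,v)$. Give the pair $\{u,v\}$ the weight $\max\{q(u,v),q(v,u)\}$. Add the pairs one at a time to the empty graph on $V$, in order of decreasing weight. The connected components which appear at some stage are called \emph{blocks}. They are found by treating all stages in parallel.

A block $C$ with $|C|>1$ arises when a pair of some weight $\theta_C>0$ joins two blocks, the \emph{halves} of $C$. The block $C$ has a spanning tree of pairs of weight at least $\theta_C$. Every step $s$ which enters a half of $C$ from outside that half satisfies $q(s)\le\theta_C$.

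\smallskip
\emph{Visits.} A \emph{visit} to $C$ is a maximal time interval during which $X$ is in $C$. Its children are the successive visits to the halves of $C$ which it contains. This gives an ordered tree, whose root is the visit to $V$ and whose leaves are the visits to single states.

The \emph{type} of a visit is $(C,s,s')$, where $s$ is the entering step and $s'$ is the leaving step. We use a dummy step ending at $r$ for an entrance at time $0$, and another dummy step for the exit from $V$. Only types of positive probability are considered.

Let $g_C(u,s')$ be the probability that $X$, started at $u\in C$, leaves $C$ by the step $s'$, and put $g_V=1$. These numbers solve linear systems. Inside a visit of type $(C,s,s')$, a child visit to a half $C'$ which begins at $u$ ends with the step $t$ with probability
\begin{equation}\label{eq:doob}
\frac{g_{C'}(u,t)}{g_C(u,s')}\times
\begin{cases}
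g_C(v,s'),&\text{if $t$ ends at $v\in C$,}\\
1_{t=s'},&\text{if $t$ leaves $C$.}
\end{cases}
\end{equation}
By the strong Markov property, the types of the children form a Markov chain with these transitions. Given their types, the children are independent, and the law of each depends only on its type. The tree of visits can therefore be generated from the root downwards.

\smallskip
\emph{Needed visits.} A visit to a half of $C$ is \emph{needed} if some state of $C$ has not been seen strictly before the visit begins. The root is also needed. The first visit to each state is needed, and so is the parent of a needed visit. Put $J=2n^5$. We claim that
\begin{equation}\label{eq:needed}
\Pr(\text{there are at least $J$ needed visits})\le n2^{-n}.
\end{equation}

Fix $C$, and call a step \emph{counted} if it enters a half of $C$ from outside that half. Suppose that $q(u,v)\ge\theta_C$. The mean time between two uses of the step $(u,v)$ is $1/q(u,v)$. A round trip between $u$ and $v$ thus has mean duration at most $1/\theta_C$.

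The mean number of uses of a step $s$ during a round trip is $q(s)$ times its mean duration \cite[Chapter 2]{AF}. A round trip therefore contains at most $n^2$ counted steps on average. Now let the chain reach $C$ and then tour the spanning tree of $C$. From any starting state, the mean number of counted steps until all of $C$ has been seen is at most $1+(n-1)n^2\le n^3$.

By Markov's inequality and the strong Markov property, applied $n$ times, this number exceeds $2n^4$ with probability at most $2^{-n}$. Each visit to a half of $C$ begins at time $0$ or with a counted step. There are at most $n-1$ blocks with $|C|>1$, and $1+(n-1)(1+2n^4)<J$. This proves \eqref{eq:needed}.

\smallskip
\emph{Lists.} A \emph{label} is an element of $\{1,\dots,J^3\}$. For each label $i$ and each type $\tau$ whose block is not a single state, draw independently a list $\mathcal L(\tau,i)$. It consists of the types of the children of a visit of type $\tau$, truncated after $J$ entries, and each entry carries an independent uniform label. To draw a list, we compose $J$ independent random maps with the transitions \eqref{eq:doob}. All lists together take $O(1)$ rounds.

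Start from the root type with a uniform label, and give each node $(\tau,i)$ the children $\mathcal L(\tau,i)$. This defines a finite ordered tree $\mathbb T$, which we never write out. A child of a node with block $C$ is again called needed if some state of $C$ has no leaf before it in depth-first order.

\smallskip
\emph{A sequential procedure.} Go through the needed nodes of $\mathbb T$ in depth-first order, and record the entering step at the first leaf of each state. First leaves and their ancestors are needed, so the lists of the other nodes are never consulted. \emph{Interrupt} the procedure on arrival at the $J$-th needed node, or at a needed node whose label occurred at an earlier needed node.

Before the interruption no list is consulted twice, and the truncation has no effect. Up to the interruption, the procedure thus has the same law as if it were run on the true tree of visits of $X$, with independent uniform labels.

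In the true tree, the interrupting visit begins at a time $S$ which is a stopping time for $X$ and the labels of the visits already begun. We know $X_S$ and all first entrances up to time $S$. After an interruption we discard the lists and continue with a fresh chain from $X_S$. To do so, we draw at most $n$ times the step by which the chain leaves the set of states seen so far. By the strong Markov property, the output has exactly the required law.

The whole procedure takes $O(J)$ rounds in expectation, also conditionally on an interruption. By \eqref{eq:needed}, an interruption has probability at most $n2^{-n}+J^2/J^3$.

\smallskip
\emph{Parallel evaluation.} The lists define an acyclic directed multigraph of polynomial size on the pairs $(\tau,i)$. Powers of its adjacency matrix give, for each pair and each block $D$, the number of nodes with block $D$ in the subtree of that pair.

For $j\le J$, these numbers determine which child of $(\tau,i)$ contains the $j$-th such node, and the rank $j'\leq j$ of this node within that child. This is a map on a set of polynomial size. By iterating it we find, in $O(1)$ rounds, the paths from the root of $\mathbb T$ to the first $J$ nodes of every block.

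In particular, we find the first leaf of every state which has one. By comparing paths, we decide which of the nodes found are needed. The needed nodes with a given block form an initial segment of the nodes with that block. We can therefore decide whether the sequential procedure is interrupted.

If it is not, then one of the $J$ children of the root is not needed, so every state has a leaf. We return the entering steps of the first leaves, which is the output of the sequential procedure. If it is, we run the sequential procedure with the same lists. The expected number of rounds is
\[
O(1)+O(J)\big(n2^{-n}+J^{-1}\big)=O(1).\qedhere
\]
\end{proof}

\paragraph{Arborescences.} Consider a directed graph without loops, with positive arc weights and a vertex $r$ which can be reached from every vertex. An \emph{arborescence} is a choice of one outgoing arc at each $v\neq r$ which creates no directed cycle. Its weight is the product of the weights of its arcs.

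We use the Aldous-Broder theorem in the following form \cite{Aldous,Broder,FM}. Let $P$ be an irreducible transition matrix with stationary law $\pi$. Run from $r$ the reversed chain, whose transitions are $\pi(v)P(v,u)/\pi(u)$ from $u$ to $v$. Let each $v\ne r$ point to the state $p(v)$ from which it is first entered. Then the resulting arborescence has probability proportional to $\prod_{v\neq r}P(v,p(v))$.

\begin{lemma}\label{lem:arb}
Suppose that the graph has at most $n$ vertices and rational weights of total length $n^{O(1)}$. Then an arborescence can be sampled exactly, with probability proportional to its weight, within the bounds of Lemma \ref{lem:chain}.
\end{lemma}

\begin{proof}
The case of one vertex is trivial. Otherwise, merge parallel arcs by adding their weights, and choose among them at the end in proportion to their weights. Add arcs of weight one from $r$ to all other vertices, and normalise the outgoing weights at each vertex. This does not change the law of the arborescence, and it gives an irreducible matrix $P$. Apply Lemma \ref{lem:chain} to the reversed chain.
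\end{proof}

\paragraph{Proof of Theorem \ref{thm:main}.} We merge parallel edges in the same way. By counting, we find and delete all edges which lie in no perfect matching. Components consisting of a single edge belong to every matching, and we set them aside. All other components are elementary. In each of them we fix an embedding, Kasteleyn signs, and an edge $e_0$.

Draw the numbers $\lambda_e$ independently and uniformly from $\{j/n^3:1\le j\le n^2\}$. The product over all components of the polynomials of Lemma \ref{lem:soft} has degree at most $n^2/2$. By the Schwartz-Zippel lemma \cite{Schwartz}, the weights $\nu_\lambda$ are regular on every component with probability at least $1/2$. We test this using \eqref{def:rhosigma} and \eqref{eq:gauge}, and we redraw $\lambda$ until it holds.

From now on $\lambda$ is fixed, and $\varphi$, $p_0$, and the pieces refer to $\nu_\lambda$. They are computed in $O(1)$ rounds, and all numbers involved have $n^{O(1)}$ bits.

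All pieces have length at most one. Let $\mu$ be the smallest positive length, and put $\eta=(\mu/2)^n$. Set $\tilde\ell(a)=\ell(a)$ if $\ell(a)>0$, and $\tilde\ell(a)=\eta$ otherwise. Identify the root faces of all components to a single vertex $r$. Give an arc which uses the piece $a$ the weight $1/\tilde\ell(a)$.

An arborescence of this graph consists of one forest in each component. Its weight is a constant multiple of $\prod_b\tilde\ell(a_b)$. We repeat the following attempt until it succeeds.
\begin{enumerate}
\item Sample an arborescence by Lemma \ref{lem:arb}. Reject it if $\ell(a_b)=0$ for some $b$.
\item Independently in each component, take $M^-$ with probability $p_0$, and $M^+$ otherwise. Let $M$ be the union of these matchings.
\item Accept $M$ with probability $\prod_{e\in M}\frac{1-1/n}{1-\lambda_e}$.
\end{enumerate}
The rule in Lemma \ref{lem:two} only requires connected components, so an attempt takes $O(1)$ rounds in expectation.

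There are at most $\prod_b(\deg b-1)\le 2^n$ selections. The arborescences rejected in step 1 thus contribute at most $2^n\eta=\mu^n$ to the sum of $\prod_b\tilde\ell(a_b)$. By Theorem \ref{thm:forest}, at least one arborescence is not rejected, and it contributes at least $\mu^n$. Step 1 therefore succeeds with probability at least $1/2$.

Given that step 1 succeeds, the forests are independent and have the law of Theorem \ref{thm:forest}. Hence $M$ has law $\PP_\lambda$ after step 2.

Step 3 succeeds with probability at least $(1-1/n)^{n/2}\geq1/2$. All perfect matchings have the same number of edges, so this step cancels exactly the factors $1-\lambda_e$. An accepted matching thus has law $\PP$, whatever the value of $\lambda$.

The attempts are independent, and each succeeds with probability at least $1/4$. The expected total number of rounds is therefore $O(1)$. With probability $1-O(1/n)$, it is $O(\log n)$. \qed

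\section{Parallel sampling of planar Ising models}\label{sec:ising}

\paragraph{The Ising model.} Let $H$ be a simple planar graph with rational parameters $x_e\in(0,1]$ on its edges. For a spin configuration $s$ with values $\pm1$ on the vertices, let $\Delta(s)$ be the set of edges whose ends have opposite spins. Sets of this form are called \emph{cuts}. The ferromagnetic Ising model without external field gives $s$ a probability proportional to $\prod_{e\in\Delta(s)}x_e$.

Fisher \cite{Fisher} mapped this model to dimers on a planar graph which is not bipartite, so the polynomial bounds quoted in the introduction apply to it. RNC samplers for ferromagnetic models in a nonzero external field were found in \cite{CGZZ}. The next result needs no field and holds at all temperatures, including critical ones.

\begin{theorem}\label{thm:ising}
The ferromagnetic Ising model on a planar graph, without external field, can be sampled exactly with $n^{O(1)}$ processors in expected time $O(\log^3n)$.
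\end{theorem}

\paragraph{Reduction of the domain by a second copy.} Part (i) of the next lemma is the classical duplication of variables, see \cite{Ginibre}. Part (ii) is the bosonisation of \cite{Dubedat,BdT}. We include the short proofs.

\begin{lemma}\label{lem:xor}
Suppose that all $x_e<1$. Let $s$ and $s'$ be independent samples of the Ising model, and put $D=\Delta(ss')$.
\begin{enumerate}
\item[(i)] Given $D$, the law of $s$ is the Ising model on $H\setminus D$ with parameters $x_e^2$.
\item[(ii)] A set with the law of $D$ can be read off in one round from a sample of a planar bipartite dimer model with rational weights. This model is constructed from $H$ in $O(1)$ rounds.
\end{enumerate}
\end{lemma}

\begin{proof}
The pair $(s,ss')$ has weight
\[
\prod_{e\in D}x_e\prod_{e\in\Delta(s)\setminus D}x_e^2,
\]
which proves (i).

For (ii), the components of $H$ can be treated together, so assume that $H$ is connected and has an edge. Put
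\[
\alpha_e=\frac{2x_e}{1+x_e^2},\qquad \beta_e=\frac{1-x_e^2}{1+x_e^2},\qquad\text{so that }\ \alpha_e^2+\beta_e^2=1.
\]
An edge $e=uv\notin D$ contributes the factor $\frac12(1+x_e^2)(1+\beta_es_us_v)$. We expand the product and sum over $s$. A cut $D$ then has probability proportional to
\begin{equation}\label{eq:xor}
\prod_{e\in D}\alpha_e\sum_{Q}\prod_{e\in Q}\beta_e,
\end{equation}
where $Q$ runs over the edge sets which are disjoint from $D$ and have even degree at every vertex.

A \emph{flag} consists of an edge of $H$, one of its ends, and one of its sides. Join the two flags of $e$ with the same end by an edge of weight $\alpha_e$. Join the two flags of $e$ with the same side by an edge of weight $\beta_e$. At each corner of $H$, join the two flags bordering it by an edge of weight one. The resulting graph is planar. It is also bipartite: colour a flag according to whether its side is on the left or on the right, as seen from its end.

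Given a perfect matching, put $\chi(c)=1$ if the edge at the corner $c$ is used, and $\chi(c)=0$ otherwise. Given $\chi$, the remaining flags of each $e$ must be matched among themselves. The total weight of the ways to do so is
\begin{itemize}
\item $1$ if $\chi$ is constant around $e$, where we use $\alpha_e^2+\beta_e^2=1$;
\item $\alpha_e$ if $\chi$ equals $0$ at one end of $e$ and $1$ at the other;
\item $\beta_e$ if $\chi$ equals $0$ on one side of $e$ and $1$ on the other;
\item $0$ in all other cases.
\end{itemize}
Let $D$ and $Q$ be the sets of edges in the second and in the third case.

Two disjoint sets $D$ and $Q$ prescribe where $\chi$ changes between neighbouring corners. Such a function $\chi$ exists exactly when the number of changes is even around every vertex and every face of $H$. This means that $Q$ has even degrees and that $D$ is a cut. In that case there are exactly two such functions. The law of $D$ is therefore given by \eqref{eq:xor}.
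\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ising}]
First suppose that $x_e\le1-\frac1{2n}$ for all $e$. Sample $D$ by Lemma \ref{lem:xor}(ii) and Theorem \ref{thm:main}. Delete the edges of $D$ and square the remaining parameters. By Lemma \ref{lem:xor}(i), an exact sample of this random reduced model is an exact sample of the original one.

The reduced model is again a planar ferromagnetic Ising model, so the reduction can be repeated. We do it $k=\lceil\log_2(4n^2)\rceil$ times. The parameters keep $n^{O(1)}$ bits, so this takes expected time $O(\log^3n)$. The final parameters satisfy
\[
y_e=x_e^{2^k}\le e^{-2n}\le\frac1{2n}.
\]

Now include each remaining edge independently with probability $y_e/(1+y_e)$, and repeat until the resulting set is a cut. The empty set is a cut, so each trial succeeds with probability at least $1/2$. The accepted cut has probability proportional to the product of its parameters $y_e$. A uniformly chosen spin configuration with this cut is thus an exact sample of the last model.

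In general, let $E_0$ be the set of edges with $x_e>1-\frac1{2n}$. Sample $s$ from the Ising model on $H\setminus E_0$ as above. Accept it with probability $\prod_{e\in E_0\cap\Delta(s)}x_e\ge\frac12$, and start again otherwise. The accepted configuration has the required law.
\end{proof}

\end{document}
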